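\documentclass[12pt]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{conj}[thm]{Conjecture}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\OP}{\operatorname}

\begin{document}

\title[Cotangent bundles of simply connected four-manifolds]{Homeomorphic simply connected four-manifolds have symplectomorphic cotangent bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that two closed simply connected smooth four-manifolds have symplectomorphic cotangent bundles if and only if they are homeomorphic. In particular, contrary to a conjecture going back to Arnold, the cotangent bundle of a closed manifold does not determine its smooth structure.
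\end{abstract}


\maketitle

\section{Introduction}
Two families of conjectures by Arnold predict that symplectic topology retains the differential topology of a manifold. The first bounds the number of Hamiltonian fixed points, or of Lagrangian intersections, from below by a Morse number. The second is the nearby Lagrangian conjecture \cite{Arnold}, according to which a closed exact Lagrangian submanifold of a cotangent bundle is Hamiltonian isotopic to the zero section. Its best known consequence would be the following.

\begin{conj}[see \cite{ES,HS}]
\label{conj}
Two closed smooth manifolds with symplectomorphic cotangent bundles are diffeomorphic.
\end{conj}

Concerning the first family, Dimitroglou Rizell--Golovko \cite{DRG} showed that, under asphericity assumptions, Floer theory gives the \emph{stable} Morse number as a lower bound. In other words, it recovers the Morse theory of $X\times\R^k$. They also point out that the Morse number of an exotic four-sphere would differ from its stable Morse number. Dimension four is indeed where stabilisation forgets the most, since it restores the Whitney trick. It is therefore the natural place to ask whether symplectic topology sees anything unstable. Eliashberg asked whether four-manifolds that are distinguished by gauge theory can also be distinguished by their cotangent bundles; see \cite{HS}.

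For simply connected manifolds we show that the answer is always negative.

\begin{thm}
\label{thm:main}
Let $X_-$ and $X_+$ be closed simply connected smooth four-manifolds which are h-cobordant. Then $T^*X_-$ and $T^*X_+$, with their canonical symplectic forms, are symplectomorphic.
\end{thm}

\begin{remark}
The symplectomorphism is automatically exact. It is obtained by an infinite process, and we make no claim about its behaviour at infinity. In particular, we do not decide whether the unit cotangent bundles are contactomorphic.
\end{remark}

Together with theorems of Wall and Freedman, this classifies the cotangent bundles in question.

\begin{cor}
\label{cor:main}
Two closed simply connected smooth four-manifolds have symplectomorphic cotangent bundles if and only if they are homeomorphic. In particular, Conjecture \ref{conj} is false.
\end{cor}

The proof has three parts. In Section \ref{sec:normal} we encode the h-cobordism by a hypersurface in a product $\Sigma^3\times\R$. A curve in the plane then determines a Lagrangian immersion of $X_+$ into $T^*X_-$, whose double points record the handles of the h-cobordism. In Section \ref{sec:whitney} we remove these double points by a Whitney trick for Lagrangians. It works in dimension four because the region swept out when two sheets are brought together along a disc is only three-dimensional, and hence subcritical.

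This produces Lagrangian embeddings in both directions, which is much less than a symplectomorphism. The main point is that these embeddings are invertible, in a sense explained in Section \ref{sec:generalities}. For this we prove, in Section \ref{sec:flat}, that all ways of perturbing away a flat double locus differ by invertible embeddings. Combined with the light bulb theorem for discs, this makes the outcome of the Whitney trick a deformation invariant. In Section \ref{sec:proof} the composite of the two embeddings is then computed by straightening a plane curve.

\section{Background and previous results}

All manifolds are smooth, and corners are rounded when convenient. The letters $X$ and $X'$ denote closed simply connected four-manifolds.

\subsection{Four-manifolds and h-cobordisms}
\label{sec:four}
An h-cobordism $W$ from $X_-$ to $X_+$ can be built from handles of index two and three. In the middle level $X_0$ we may assume that the attaching spheres $A_i$ of the $3$-handles and the belt spheres $B_j$ of the $2$-handles are transverse and satisfy $A_i\cdot B_j=\delta_{ij}$; see \cite{FQ,Kirby}. We use two further results.

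\begin{thm}[Casson \cite{Casson}; see also {\cite[Chapter 7]{FQ}}]
\label{thm:casson}
\begin{enumerate}
\item After finger moves between the $A_i$ and the $B_j$, the complement in $X_0$ of the union of all these spheres is simply connected.
\item Let $d_j$ be properly immersed discs in a compact simply connected four-manifold, and assume that there are homology classes $T_i$ with $T_i\cdot d_j=\delta_{ij}$. After finger moves, the complement of the discs is simply connected.
\end{enumerate}
\end{thm}

\begin{thm}[Gabai \cite{Gabai}, Kosanovi\'c--Teichner \cite{KT}]
\label{thm:bulb}
Consider two properly embedded discs in a compact simply connected four-manifold which agree near their boundary. Assume that this boundary circle meets an embedded two-sphere in the boundary of the manifold transversely in a single point. If the discs are homotopic relative to the boundary, then they are isotopic relative to the boundary.
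\end{thm}

Such a sphere is said to be \emph{dual} to the circle. By the Hurewicz theorem, it suffices that the discs be homologous. The theorem extends to finite systems of disjoint discs, provided that each boundary circle has a dual sphere missing the other circles. Indeed, the complement of one of the discs is simply connected and its second homology injects into that of the manifold, so one can argue by induction.

\subsection{Generalities from symplectic geometry}
\label{sec:generalities}
Since $X'$ is simply connected, every Lagrangian immersion of $X'$ into an exact symplectic manifold $M$ is exact, and every Lagrangian isotopy is Hamiltonian. A \emph{Weinstein neighbourhood} of a Lagrangian embedding $e\colon X'\to M$ is an extension of $e$ to a symplectic embedding of an open, fibrewise star-shaped subset $O\subset T^*X'$. We identify $O$ with its image.

A \emph{morphism} $X'\to X$ is an isotopy class of Lagrangian embeddings $X'\to T^*X$. The composite $e\circ e'$ is obtained by scaling $e'$ into a Weinstein neighbourhood of $e$. The uniqueness of Weinstein neighbourhoods shows that this defines a category, whose identities are the zero sections. Two morphisms $e_0,e_1\colon X'\to X$ are \emph{equivalent} if $e_1=e_0\circ v$ for an invertible morphism $v$. Every morphism is a homotopy equivalence \cite{AK}.

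The next lemma is a form of Mazur's swindle. For its use in symplectic geometry, see \cite{EG,CE,Courte}.

\begin{lem}
\label{lem:swindle}
If there is an invertible morphism $X'\to X$, then $T^*X'$ and $T^*X$ are symplectomorphic.
\end{lem}
\begin{proof}
Write $D_RX'$ for the closed codisc bundle of radius $R$. For a symplectic embedding $\phi$ and $0<s\le1$, put $\phi_s=s^{-1}\phi(s\,\cdot)$, using the fibrewise scalings. Taking $s$ small, we see that every morphism is represented by a symplectic embedding $D_RX'\to T^*X$, for any $R$.

Two such representatives differ by a Hamiltonian diffeomorphism of $T^*X$. Indeed, we may assume that they agree near the zero section. Then the two paths $\phi_s$ reach the same embedding for small $s$, and isotopies of $D_RX'$ extend to ambient Hamiltonian isotopies.

We can therefore choose, one after the other, symplectic embeddings
$$D_{R_1}X'\to D_{R_2}X\to D_{R_3}X'\to D_{R_4}X\to\cdots,\qquad R_n\nearrow\infty,$$
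which alternately represent the morphism and its inverse, and such that each composite of two consecutive maps is the inclusion. The odd maps extend one another, as do the even maps. Their unions are mutually inverse symplectomorphisms.
\end{proof}

The flexibility that we need comes from Gromov's h-principle for Legendrian immersions, in its relative, parametric and $C^0$-dense form \cite{Gromov}, \cite[Chapter 16]{EM}.

\begin{lem}
\label{lem:h}
Let $j\colon C\to M$ be an exact Lagrangian embedding into an exact symplectic eight-manifold. Let $\Lambda_0\subset\Lambda\subset C$ be smooth polyhedra of dimension at most three, such that $j(\Lambda)$ is closed and $\Lambda\setminus\Lambda_0$ has compact closure.
\begin{enumerate}
\item If $j|_\Lambda$ is homotopic relative to $\Lambda_0$ to a map into an open set $O$, then a compactly supported Hamiltonian diffeomorphism moves $j(\Lambda)$ into $O$.
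\item Assume that $\Lambda$ is obtained from $\Lambda_0$ by attaching $2$-cells. Let $j'$ be a Lagrangian embedding which equals $j$ near $\Lambda_0$, and such that $j'|_\Lambda$ and $j|_\Lambda$ are homotopic relative to $\Lambda_0$. Then $\psi\circ j=j'$ near $\Lambda$ for a compactly supported Hamiltonian diffeomorphism $\psi$.
\end{enumerate}
\end{lem}
\begin{proof}
Extend the homotopy to a neighbourhood of $\Lambda$, and cover it by Lagrangian bundle monomorphisms. In (2) these may be chosen to end at $dj'$, since $\pi_2(U(4))=0$. Apply the h-principle to the Legendrian lifts in $M\times\R$. This gives an exact Lagrangian regular homotopy $j_s$ of a neighbourhood of $\Lambda$, which is fixed near $\Lambda_0$ together with its primitive. It starts at $j$ and ends at a map into $O$, respectively at $j'$.

Since $3+3+1<8$, after a generic perturbation every $j_s$ is injective on $\Lambda$, and hence an embedding near $\Lambda$. An exact Lagrangian isotopy extends to a Hamiltonian one. The Hamiltonian can be taken to vanish near $j(\Lambda_0)$, and so it can be cut off.
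\end{proof}

The hypothesis of (1) will be checked as follows. Suppose that $X'\to M$ is a Lagrangian embedding and a homotopy equivalence, with Weinstein neighbourhood $O$. For a compact polyhedron $A\subset O$ of dimension at most five,
\begin{equation}
\label{eq:excision}
O\setminus A\hookrightarrow M\setminus A\quad\text{is a homotopy equivalence.}
\end{equation}
Indeed, both spaces are simply connected by general position, and the relative homology vanishes by excision.

Finally, we fix functions $\rho_\eta\colon\R\to[-2\eta,2\eta]$, depending smoothly on a small $\eta>0$ and supported in $|t|\le3\sqrt\eta$, such that
$$\rho_\eta(t)=t\ \text{ for }|t|\le\eta,\qquad-\sqrt\eta<\rho_\eta'(t)<1\ \text{ for }|t|>\eta.$$
They are used to flatten functions. If $\mu(x)\in[0,1]$ is a cut-off function, then $t-\mu(x)\rho_\eta(t)$ vanishes on $\{\mu=1\}\times[-\eta,\eta]$ and has positive $t$-derivative elsewhere. As $\eta\to0$, the part of the graph of its differential which differs from that of $dt$ converges into the \emph{cone}
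\begin{equation}
\label{eq:cone}
\{s\,dt|_{(x,0)}\ :\ x\in\OP{supp}\mu,\ 0\le s\le1\}.
\end{equation}

\subsection{Previous results}
In high dimensions, cotangent bundles do detect some smooth structures. This was first shown by Abouzaid \cite{Abouzaid} for exotic spheres, and extended by Ekholm--Smith \cite{ES} and Ekholm--Kragh--Smith \cite{EKS}. Further restrictions on nearby Lagrangians concern the simple homotopy type \cite{AK} and the normal invariant \cite{AACK,PS}. None of these separates h-cobordant manifolds.

In the opposite direction, Knapp \cite{Knapp} proved that homeomorphic orientable \emph{open} four-manifolds have symplectomorphic cotangent bundles. In that case all handles are subcritical. For closed manifolds the difficulty lies in the one critical handle; compare Eliashberg--Ganatra--Lazarev \cite{EGL}. Recent preprints disprove the Morse number form of the fixed point conjecture \cite{OAI1} and the nearby Lagrangian conjecture \cite{OAI2}. The Lagrangian of \cite{OAI2} has large dimension and is diffeomorphic to the base, so it does not bear on Conjecture \ref{conj}. We know of no earlier counterexample to Conjecture \ref{conj} in any dimension.

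Several of our tools have precedents. The normal form of Section \ref{sec:normal} is a version of the exchange of dotted and zero-framed circles in the cork theorem \cite{CFHS,Matveyev,Kirby}. Different Whitney tricks were found by Eliashberg--Murphy \cite{EMu}, using loose Legendrians, and by Casals--Pancholi--Presas \cite{CPP}. The idea of using subcritical flexibility to enlarge an intersection set before simplifying it appears in the work of Buhovsky--Humili\`ere--Seyfaddini \cite{BHS}.

\section{Examples of four-manifolds with the same cotangent bundle}
\label{sec:examples}

\subsubsection*{Complex surfaces}
Donaldson \cite{Donaldson} showed that a Dolgachev surface is homeomorphic, but not diffeomorphic, to $\C P^2\#9\overline{\C P}{}^2$. These two projective surfaces have symplectomorphic cotangent bundles.

\subsubsection*{Infinite families}
The knot surgery of Fintushel--Stern \cite{FS} gives infinitely many smooth structures on the $K3$ surface, which are distinguished by their Seiberg--Witten invariants. Hence a single symplectic eight-manifold is the cotangent bundle of infinitely many different closed manifolds. Some of these bases admit symplectic forms and some do not.

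\subsubsection*{Homotopy spheres}
The cotangent bundle of every homotopy four-sphere is symplectomorphic to $T^*S^4$, whatever its Morse number may be.

\section{A normal form for the h-cobordism}
\label{sec:normal}

We use the notation of Section \ref{sec:four}. Let $\Pi\subset X_0$ be a regular neighbourhood of the union of the spheres $A_i$ and $B_j$, and let $\Omega$ be the closure of its complement. By Theorem \ref{thm:casson} we may assume that $\Omega$ is simply connected. Set aside one positive point of each $A_i\cap B_i$, and group the remaining points of each $A_i\cap B_j$ into pairs of opposite sign.

\subsection{A three-dimensional model}
Let $F$ be an oriented surface which is a regular neighbourhood of a union of oriented circles $a_i$ and $b_j$, meeting in the same pattern and with the same signs as the spheres $A_i$ and $B_j$. The cyclic order of the points on each circle can be prescribed freely. We choose it so that paired points are consecutive on both circles.

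The two arcs joining a pair form a loop. Since the signs are opposite, this loop is parallel to a boundary component of $F$. We denote these boundary components by $c_1,\dots,c_m$. Let $D$ be a union of discs glued to them, and let $\widehat F$ be a closed surface containing $F\cup D$. Because of the unpaired points, $F\cup D$ has no closed component.

Let $U$ be a three-manifold with a proper Morse function $h\colon U\to\R$ and a gradient-like field $\xi$, with the following properties. The middle level $h^{-1}(0)$ is $\widehat F$. The critical points have index one and value $-1$, with belt circles $b_j$, or index two and value $1$, with attaching circles $a_i$. Near $\widehat F$ we use the flow coordinates $(x,t)$, where $x\in\widehat F$ and $t=h$.

Let $N\subset\{|h|\le2\}$ be the complement of the trajectories through $\widehat F\setminus F$. It is a thickening of $F$, with $2$-handles attached along the $a_i$ on one side and along the $b_j$ on the other. It is a handlebody, namely a regular neighbourhood of the graph formed by the critical points and the trajectories between them. At each crossing of the circles there is a saddle-shaped meridian disc of $N$, whose boundary meets $\partial F$ once in each of the four corners at that crossing. Choose one crossing from each pair. This gives disjoint meridian discs, the $i$-th of which meets $c_j$ in $\delta_{ij}$ points.

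Choose $\chi\colon\widehat F\to[0,1]$, equal to $1$ exactly on $F$ and supported in a collar neighbourhood of $F$, and extend it to a $\xi$-invariant function on $U$. Choose $\rho\colon\R\to\R$ supported in $(-4,4)$, with $\rho(t)=t$ for $|t|\le2$ and $\rho'<1$ elsewhere. For a small $\varepsilon>0$, put $g=\varepsilon(h-\chi\rho(h))$. Then
\begin{equation}
\label{eq:g}
g=0\text{ on }N,\qquad\xi g>0\text{ off }N,\qquad g=\varphi(x)\,t\text{ near }\widehat F,
\end{equation}
where $\varphi\ge0$ vanishes exactly on $F$. The circles $c_j$ are framed by $\xi$.

\subsection{The normal form}

\begin{prop}
\label{prp:normal}
There is a closed three-manifold $\Sigma$ containing a neighbourhood of $N$, and a closed hypersurface $Y$ which divides $\Sigma\times[-2,2]_r$ into two parts $V_\pm\supset\Sigma\times\{\pm2\}$. There are also compact four-manifolds $H$ and $E$ with $\partial H=\Sigma$ and $\partial E=Y$, such that the following holds.
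\begin{enumerate}
\item $X_\pm\cong H\cup V_\pm\cup E$. Let $K$ be the space obtained by gluing $E$ to $H$ by the projection $Y\to\Sigma$. Then the maps $X_\pm\to K$ which project $V_\pm$ to $\Sigma$ are homotopy equivalences.
\item Coorient $Y$ towards $V_+$. Its conormal is a positive multiple of $-dr$ exactly along $N\times\{0\}$. Near this set, $Y$ is the graph $r=g$.
\item The circles $c_j\subset\Sigma$ bound immersed discs $d_j^H$ in $H$, and the circles $c_j\times\{0\}\subset Y$ bound immersed discs $d_j^E$ in $E$. With respect to the given framings,
$$d_i^H\cdot d_j^H=0=d_i^E\cdot d_j^E\quad\text{for all }i,j.$$
The spheres $d_j^H\cup d_j^E$ are null-homologous in $K$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: the cobordism over $\Pi$.} Enlarge $N$ to a compact manifold $R\subset U$, by replacing $F$ with a collar neighbourhood that contains $\OP{supp}\chi$ and by replacing $|h|\le2$ with $|h|\le5$. Let $\Delta=[-2,2]_r\times[-1,1]_a$, and put
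$$\Phi=(g-g^3)+(r^3-ar)\colon R\times\Delta\to\R.$$
The two summands, regarded as functions on $R$ and on $\Delta$, have $0$ as their only critical value. Both have the following property:
\begin{itemize}
\item[$(*)$] at a critical point of the restriction to the boundary, the value and the outward derivative are non-zero and have the same sign.
\end{itemize}
The signs of the summands therefore make $R$ and $\Delta$ into cobordisms between manifolds with boundary. Moreover, $0$ is a regular value of $\Phi$ on $\partial(R\times\Delta)$, and the two parts $\partial_\pm=\{\pm\Phi\ge0\}$ of this boundary are the ends of the product cobordism.

The cobordism $\Delta$ is a single $1$-handle. Hence the handles of $R$ become $2$- and $3$-handles of $R\times\Delta$, with a Morse function of the form $h+u^2-v^2$. The attaching and belt spheres are the suspensions of the $a_i$ and $b_j$, and they meet in the same pattern. The middle level collapses onto its part $\{uv=0\}$, which is the double of $R$ along its middle level, and from there onto the spheres. It is thus a plumbing of trivial disc bundles over the spheres.

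Such a plumbing is determined by the signed intersection pattern, and the framing of an embedded two-sphere is unique. So we may identify $R\times\Delta$ with the part of $W$ that lies over $\Pi$. This gives
$$X_\pm=\Omega\cup\partial_\pm,\qquad\partial\Omega=\partial(R\times\Delta)\cap\{\Phi=0\}.$$

\emph{Step 2: the hypersurface.} Let $R^+=(R\times\{1\})\cup(\partial R\times[-1,1]_a)$, with the corner rounded close to $\partial R$. Then $R^+\times[-2,2]_r$ is a part of $\partial(R\times\Delta)$. In this part put $Y^0=\{\Phi=0\}$ and $V^0_\pm=\{\pm\Phi\ge0\}$.

Consider a point of $Y^0$ at which $\partial_r\Phi=3r^2-a\le0$ and the derivative of $\Phi$ along $R^+$ vanishes. Since $g-g^3=r(a-r^2)$, the numbers $g$ and $r$ have the same sign there. Suppose that the point lies over the collar $\partial R\times[-1,1]$ or over the rounded corner. Then $g\ne0$ by $(*)$. The outward derivatives of $g-g^3$ and of $-ra$ are both zero or of the sign of $g$, and they do not both vanish. This is a contradiction.

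So the point lies over $R\times\{1\}$ and $dg=0$ there, which means that it belongs to $N\times\{0\}$. For $a=1$ we have $\Phi=(r-g)(r^2+rg+g^2-1)$. We conclude that $Y^0$ is smooth and satisfies (2). Near $\partial R^+$ it is a graph cooriented upwards.

The remainder of $\partial(R\times\Delta)$ is the product of $R$ with three sides of $\Delta$. In it $\{\Phi=0\}$ is a graph over $R$, which cuts it into two collars. After absorbing these collars we have $X_\pm=\Omega\cup V^0_\pm$. Here $\partial\Omega$ consists of $Y^0$, a copy of $R^+$, and a band $\partial R^+\times[0,1]$ between them. In $X_\pm$, the copy of $R^+$ is glued to $R^+\times\{\pm2\}$ and the band is glued to the side of $V_\pm^0$.

\emph{Step 3: the homology classes.} Let $c_j^H$ and $c_j^E$ be the copies of $c_j$ at $(r,a)=(0,-1)$ and at $(r,a)=(0,1)$. They lie in the copy of $R^+$ and in $Y^0$, respectively. They cobound disjoint annuli in $\partial\Omega$, obtained by pushing $c_j$ along the middle level to $\partial R$ and then letting $a$ vary. These annuli induce the given framings at both ends.

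Choose two-chains $d_j$ in $\Omega$ with boundary $c_j^H$. We first make the numbers $d_j\cdot d_j$ even. The parity of $d_j\cdot d_j$ is the value on $d_j$ of $w_2(X_0)$, taken relative to a trivialisation of $TX_0$ along $c_j^H$ that is determined by the framing. Let $p\in A_i$ be a point of the $j$-th pair. The Dehn twist of $A_i$ in a small circle around $p$, extended by the identity in the normal directions, is a diffeomorphism of $\Pi$ which preserves all the spheres. It preserves the homotopy classes of the loops $c_l^H$ in $\Pi$. It changes the trivialisation by the generator of $\pi_1(SO(4))$ for $l=j$, and not for any other $l$.

Change the identification in Step 1 by this diffeomorphism. Correct the $d_l$ by homotopies in $\Pi$, and by multiples of the spheres so that their intersection numbers with the spheres vanish again. They can then be moved back into $\Omega$. Since $w_2$ vanishes on the spheres, only the parity of $d_j\cdot d_j$ has changed. So all these numbers can be made even.

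The Clifford torus at one point of each pair gives classes $T_i\in H_2(\partial\Omega)$ with $T_i\cdot d_j=\delta_{ij}$ and $T_i\cdot T_j=0$ in $\Omega$. Adding multiples of them to the $d_j$, we achieve $d_i\cdot d_j=0$ for all $i,j$.

\emph{Step 4: the splitting.} Represent the $d_j$ by immersed discs $d_j^H$ with simply connected complement, using Theorem \ref{thm:casson}. Let $H\subset\Omega$ be a regular neighbourhood of $R^+\cup\bigcup d_j^H$, and write $\Sigma=\partial H=R^+\cup\Sigma'$. Take a collar $\Sigma'\times[0,1]$ outside $H$ which extends the band, and let $E$ be the rest of $\Omega$. We add this collar to $V_\pm^0$, and extend $Y^0$ over $\Sigma'$ as a graph. This gives (2) and the decomposition in (1). The space $K$ is homotopy equivalent to $\Omega\cup(R\times\Delta)\simeq W$, compatibly with the maps from $X_\pm$. This proves (1).

Extend $d_j$ by the annulus from Step 3. The resulting chain has boundary $c_j^E$ and has zero intersection number with every $d_i^H$, so it is homologous to a chain in $E$. Since $E$ is simply connected, we may take this chain to be an immersed disc $d_j^E$. The annulus is degenerate in $K$, and (3) follows.
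\end{proof}

\section{Perturbations of a flat double locus}
\label{sec:flat}

A \emph{chart} for a Lagrangian immersion $\iota\colon X'\to M$ consists of a function $f$ on an open four-manifold $\UU$ and a symplectic embedding into $M$ of a fibrewise convex open subset of $T^*\UU$. We require that the part of $X'$ mapping into the chart consists of two disjoint copies of $\UU$, called the \emph{sheets}, which map to the zero section and to the graph of $df$.

A compactly supported change of $f$ defines a new Lagrangian immersion, as long as the graph stays in the chart. Its double points in the chart are the critical points of the new function.

We call $\iota$ \emph{flat} if all of its double points lie in a chart with the following properties: the critical set $Z$ of $f$ is compact, $f|_Z=0$, and $f^{-1}(0)$ has no compact component.

\begin{prop}
\label{prp:flat}
Let $\iota\colon X'\to T^*X$ be flat. Then any two Lagrangian embeddings which are sufficiently $C^\infty$-close to $\iota$ are equivalent.
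\end{prop}

\begin{proof}
A \emph{box} is a compact four-manifold $Q$ with corners, together with a function $t$ and a vector field $\partial_t$ near its boundary. The boundary consists of a bottom $\{t=-1\}$, a top $\{t=1\}$, and a side formed by trajectories of $\partial_t$ from bottom to top. Every component of $Q$ is required to have a non-empty side. A \emph{filling} is a function on $Q$ without critical points which equals $t$ near the boundary.

An immersion is \emph{boxed} if its double locus is a box $Q$ in a chart, with $f=0$ on $Q$ and $\partial_tf>0$ just outside $Q$. Let $u$ be a filling, extended to $\UU$ with compact support. For small $\delta>0$ the function $f+\delta u$ has no critical points. Indeed, it equals $\delta u$ on $Q$, its $t$-derivative is positive just outside $Q$, and further out $df$ dominates. We obtain a morphism $e_u$, which does not depend on $\delta$ or on the extension.

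\emph{Step 1. Let $\iota\colon X'\to T^*X$ be boxed, and let $u_0,u_1$ be fillings. Then there is a boxed immersion $\iota'\colon X'\to T^*X'$, with the same box, such that
$$e'_{u_0}=\id\qquad\text{and}\qquad e_{u_0}\circ e'_{u_1}=e_{u_1}.$$}

A gradient flow of $u_0$ identifies $(Q,u_0)$ with $(P\times[-1,1],t)$, where $P$ is a compact three-manifold without closed components. Let $\kappa\colon P\to P$ be an embedding isotopic to the identity, and let $0<\eta\le1$. Define a filling $u^{\kappa,\eta}$ by
$$u^{\kappa,\eta}(\kappa(x),\eta t)=\eta\,u_1(x,t),$$
and by $u^{\kappa,\eta}=t$ at all other points.

If $\eta$ is small enough, depending on $\kappa$, we can join $u_1$ to $u^{\kappa,\eta}$ by first decreasing $\eta$ and then moving $\kappa$. The $C^1$-norms along this path are bounded by a constant independent of $\kappa$. Fix $\delta$ so small that $\delta$ times every covector over $Q$ of at most twice this size lies in the chart. Let $L$ be the image of $e_{u_0}$ for this $\delta$, and let $O$ be a Weinstein neighbourhood of it.

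Choose a two-dimensional spine $P_0\subset\OP{int}P$. The covectors $s\delta\,dt$ over $\OP{int}P\times\{0\}$, with $0<s<1$, form an exact Lagrangian in $T^*X\setminus L$. Its part over $P_0$ is three-dimensional, and lies in $O$ for $s$ near $0$ and $1$. Apply Lemma \ref{lem:h}(1) in $T^*X\setminus L$, using \eqref{eq:excision}. After moving $O$ by a Hamiltonian diffeomorphism supported away from $L$, we may assume that $O$ contains this part. Then $O$ also contains the part over a neighbourhood of $P_0$.

Choose $\kappa$ with image in this neighbourhood, and a cut-off function $\mu$ supported in it with $\{\mu=1\}=\kappa(P)$. Put $u^\flat=t-\mu\rho_\eta(t)$. By \eqref{eq:cone}, for small $\eta$ the graphs of the differentials of
$$\delta\big((1-s)u^\flat+st\big),\qquad0\le s\le1,$$
all lie in $O$. The one with $s=0$ defines a boxed immersion $\iota'\colon X'\to O\subset T^*X'$, whose box is $\kappa(P)\times[-\eta,\eta]\cong Q$. Those with $s>0$ are embedded, and they show that $e'_{u_0}=\id$.

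The morphism $e'_{u_1}$ is given by $\delta((1-s)u^\flat+su^{\kappa,\eta})$ for small $s>0$. These functions have no critical points for any $0<s\le1$. Increasing $s$ to $1$ and then returning from $u^{\kappa,\eta}$ to $u_1$, we get an isotopy to $e_{u_1}$ inside $T^*X$.

\emph{Step 2. The morphisms $e_{u_0}$ and $e_{u_1}$ are equivalent.}

Put $v=e'_{u_1}$. Apply Step 1 to $\iota'$, with the two fillings exchanged. This gives a boxed immersion $\iota''$ with $e''_{u_1}=\id$, such that $v'=e''_{u_0}$ satisfies $v\circ v'=e'_{u_0}=\id$. Apply Step 1 to $\iota''$, with the fillings in their original order. This gives $v''$ with $v'\circ v''=e''_{u_1}=\id$. So $v'$ is invertible, and hence so is $v$.

\emph{Step 3. Reduction to the boxed case.}

Choose a compactly supported function $\mu\colon f^{-1}(0)\to[0,1]$ such that $\{\mu=1\}$ is a neighbourhood of $Z$ with smooth boundary. Extend $\mu$ to the nearby levels so that it is constant along gradient lines. For small $\eta$, the set $Q=\{\mu=1,\ |f|\le\eta\}$ is a box with $t=f/\eta$, and it contains $Z$ in its interior. The sides are non-empty because $f^{-1}(0)$ has no compact component. The function $f^\flat=f-\mu\rho_\eta(f)$ defines a boxed immersion.

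Now take two Lagrangian embeddings close to $\iota$. Each is given by a small function on $X'$, which may be cut off outside a small neighbourhood of the double locus without creating double points. After a small ambient isotopy which restores the first sheet, they are given by functions $f_0$ and $f_1$ without critical points that equal $f$ outside a compact subset of $\OP{int}Q$.

The functions $(1-s)f^\flat+sf_i$ have no critical points for $0<s\le1$. So the two embeddings are isotopic to those associated with the fillings $f_i/\eta$ of the boxed immersion, and Step 2 applies.
\end{proof}

\section{The Lagrangian Whitney trick}
\label{sec:whitney}

\subsection{Whitney systems}
A \emph{crossing immersion} is a Lagrangian immersion $\iota\colon X'\to M$ all of whose double points lie in a chart of the following form. The base is a neighbourhood of $N\times J$ in $U\times(0,\infty)_\tau$, where $J$ is a finite union of compact intervals of positive length. The function is\begin{equation}
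\label{eq:f}
f(y,\tau)=\tau g(y)-k(\tau),
\end{equation}
where $k'$ vanishes exactly on $J$. By \eqref{eq:g}, the double locus is $N\times J$.

Let $X^\circ\subset X'$ be the complement of the interiors of the two copies of $N\times J$. It is simply connected, since these copies are neighbourhoods of graphs. Let $J_0$ be a component of $J$. The product of a meridian disc of $N$ with $J_0$ is bounded by a sphere in $\partial X^\circ$. In each sheet, these spheres are dual to the circles $c_j\times\{\tau\}$, $\tau\in\OP{int}J_0$.

Fix finitely many \emph{levels} $\tau_i\in\OP{int}J$. A \emph{Whitney system} $S$ is an extension of the chart, from a neighbourhood of $N\times J$ to a neighbourhood of
$$(N\times J)\cup\bigcup_i\,(D\times\{\tau_i\}).$$
The function must still have the form \eqref{eq:f}. However, away from $N$ we allow $\varphi$ in \eqref{eq:g} to be replaced by any positive function, which may depend on $i$.

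The two copies of $D\times\{\tau_i\}$ in the sheets are the \emph{discs} of $S$. The three-dimensional set of covectors $s\,df$ over $D\times\{\tau_i\}$, with $0\le s\le1$, is its \emph{cone} at $\tau_i$. By the definition of a chart, the cone meets $\iota(X')$ only along its boundary.

\begin{lem}
\label{lem:exist}
Let $M$ be exact. Suppose that we are given disjoint embedded discs in $X^\circ$ bounded by the circles $c_j\times\{\tau_i\}$ in both sheets, over which the framings extend. Assume that, for all $i$ and $j$, the two discs bounded by $c_j\times\{\tau_i\}$ form a null-homotopic sphere in $M$. Then they are the discs of a Whitney system.

Moreover, two Whitney systems with different levels and disjoint discs can be combined into one, after a small Hamiltonian perturbation of one of them supported away from $\iota(X')$.
\end{lem}
\begin{proof}
Since the framings extend, the two sheets extend to disjoint embeddings of a neighbourhood of $(N\times J)\cup(D\times\{\tau_i\})$ into $X'$. Take a Weinstein neighbourhood of the first sheet which agrees with the given chart near $N\times J$. Choose $\varphi$ so small that the graph of $df$ fits into it.

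Over $\OP{int}D\times\{\tau_i\}$ we now have two Lagrangian embeddings, namely the second sheet and the graph of $df$. They agree near the boundary and they avoid the first sheet. They are homotopic relative to the boundary, and by general position the homotopy also avoids the first sheet. Apply Lemma \ref{lem:h}(2) in the complement of a compact piece of the first sheet. After changing the Weinstein neighbourhood by the resulting Hamiltonian diffeomorphism, the second sheet is the graph of $df$ near $D\times\{\tau_i\}$.

The cone meets the rest of $\iota(X')$ in a compact subset of its interior. Since $3+4<8$, a small Hamiltonian perturbation removes these intersections. A thin neighbourhood of the cone and of $N\times J$ is then a chart. Finally, since $3+3<8$, different cones can be made disjoint by a perturbation supported away from $\iota(X')$.
\end{proof}

\subsection{Flattening and resolving}
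We say that $S$ is \emph{sufficient} if each component of $J$ across which $k'$ changes sign contains a level.

Let $\varphi_D$ be equal to $\varphi$ on $D$ and to zero elsewhere; this is a smooth function on $\widehat F$. For each level choose a bump function $\beta_i(\tau)\in[0,1]$, supported close to $\tau_i$, such that $I_i=\{\beta_i=1\}$ is an interval around $\tau_i$. Put
$$f^\flat=f-\tau\sum_i\beta_i(\tau)\,\varphi_D(x)\,\rho_\eta(t).$$
For small $\eta$ the graph of $df^\flat$ lies in the chart, as in \eqref{eq:cone}. The resulting immersion $\iota^\flat$ is a \emph{flattening} of $\iota$. Its double locus is
$$Z=(N\times J)\cup\bigcup_i\,(N'\times I_i),\qquad\text{where }N'=N\cup(D\times[-\eta,\eta]).$$

The immersion $\iota^\flat$ is flat. To see this, take the base of the chart to be a regular neighbourhood of a two-complex, and subtract constants so that $f^\flat|_Z=0$. A compact component of the zero level which misses $Z$ would enclose a non-zero extremum, which is impossible. A component which meets $Z$ leaves the chart along $\widehat F$, because $F\cup D$ has no closed component.

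\begin{prop}
\label{prp:resolve}
Let $S$ be a sufficient Whitney system for a crossing immersion $\iota\colon X'\to M$.
\begin{enumerate}
\item There are Lagrangian embeddings arbitrarily close to $\iota^\flat$. They can be chosen to form a continuous family, along which the part that differs from $\iota$ shrinks into any given neighbourhood of the cones and of $N\times J$.
\item If $M=T^*X$, the equivalence class $[\iota,S]$ of the embeddings close to $\iota^\flat$ does not depend on the flattening. It does not change when further levels are added to $S$.
\end{enumerate}
\end{prop}
We refer to the embeddings constructed in (1) as \emph{resolutions}.

\begin{proof}
(1) In $\widehat F$, the discs $D$ give honest Whitney moves for the circles $a_i$ and $b_j$. These are supported in the interior of $F\cup D$, and after them $a_i$ meets $b_j$ in $\delta_{ij}$ points. Implement them by changing $\xi$ in the slab $|t|<\eta$. Then cancel all the critical points of $h$ by \cite[Theorems 4.1 and 5.4]{Milnor}, which changes the vector field only near the remaining connecting trajectories.

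We obtain a vector field $\xi'$ on $U$, equal to $\xi$ outside the interior of $N'$, and a function $h'$ with $\xi'h'>0$. By compressing the slab, both can be made to depend smoothly on $\eta$.

The function $g^\flat=g-\varphi_D\rho_\eta$ vanishes on $N'$, and $\xi'g^\flat>0$ off $N'$. Let $\chi_1(y)$ be a cut-off function equal to $1$ near $N'$. Then
\begin{equation}
\label{eq:lyapunov}
\xi'(g^\flat+\delta\chi_1h')>0\qquad\text{for all sufficiently small }\delta>0.
\end{equation}

Let $\theta(\tau)\ge0$ be supported in $\bigcup I_i$ and positive at the levels. Since $S$ is sufficient, there is a function $w(\tau)$ near $J$ such that $w'$ vanishes at most at the levels, and has the sign of $k'$ just outside $J$. Let $\chi_2$ be a cut-off function equal to $1$ on a small neighbourhood of $Z$. Put
\begin{equation}
\label{eq:resolution}
\widetilde f=f^\flat+\delta\,\tau\,\theta(\tau)\chi_1(y)h'(y)-\delta'\chi_2(y,\tau)\,w(\tau).
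\end{equation}

For small $\delta$ and $\delta'$, any critical point of $\widetilde f$ lies in the region where $\chi_2=1$. By \eqref{eq:lyapunov}, it has $\theta(\tau)=0$, and hence $\theta'(\tau)=0$. The vanishing of $\xi\widetilde f$ then forces either $y\in N$, or $y\in N'$ and $\beta_i(\tau)=1$ for some $i$. In both cases
$$\partial_\tau\widetilde f=-k'-\delta'w'\ne0.$$
So $\widetilde f$ has no critical points, and it defines an embedding. Finally, $\delta'$, $\delta$, $\eta$ and the supports of the cut-off functions can be decreased continuously. This proves (1).

(2) Any two flattenings are joined by a smooth family of flattenings. By (1) and Proposition \ref{prp:flat}, the class is locally constant along such a family.

Now let $S\subset S'$. Multiply the functions $\beta_i$ of the additional levels by a parameter $s\in[0,1]$. In \eqref{eq:resolution}, use the functions $\theta$ and $w$ chosen for $S$, and let $\chi_2$ be equal to $1$ near the larger double locus. The argument above applies uniformly in $s$. It gives an isotopy from an embedding close to the flattening for $S$ to an embedding close to the flattening for $S'$.
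\end{proof}

\subsection{Invariance}
In this subsection $M=T^*X$.

\begin{prop}
\label{prp:independent}
Let $S$ and $S'$ be Whitney systems for $\iota$ with the same levels, exactly one in each component of $J$. If their discs are homologous in $X^\circ$ relative to the boundary, then $[\iota,S]=[\iota,S']$.
\end{prop}
\begin{proof}
Because of the dual spheres, Theorem \ref{thm:bulb} gives an isotopy of $X'$ which is fixed near the double locus and carries the discs of $S$ to those of $S'$. Extend it to a Hamiltonian isotopy of $M$ which preserves $\iota(X')$ and is the identity near the double locus. This reduces us to the case when $S$ and $S'$ have the same discs. Their cones may still be unrelated.

The chart of $S$ also defines a Whitney system $S''$ at slightly different levels. Its discs are disjoint from those of $S$, and therefore from those of $S'$. By Lemma \ref{lem:exist}, $S''$ can be combined with $S$ as well as with $S'$. Proposition \ref{prp:resolve}(2) gives
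$$[\iota,S]=[\iota,S\cup S'']=[\iota,S'']=[\iota,S'\cup S'']=[\iota,S'].\qedhere$$
\end{proof}

\begin{lem}
\label{lem:persist}
Let $S$ be a sufficient Whitney system for $\iota$. Let $\iota'$ be a crossing immersion which agrees with $\iota$, as does its chart, on fixed neighbourhoods of the sets $N\times\{\tau_i\}$. If $\iota'$ is sufficiently $C^\infty$-close to $\iota$ and the discs of $S$ avoid its double locus away from their boundary, then it has a Whitney system $S'$ with the same discs. If $S'$ is sufficient, then $[\iota',S']=[\iota,S]$.
\end{lem}
\begin{proof}
Over a neighbourhood of $(N\cup D)\times\{\tau_i\}$, each sheet of $\iota'$ differs from that of $\iota$ by a small closed one-form which vanishes near $N\times\{\tau_i\}$. Since $H^1(N\cup D,N)=0$, the form has a primitive that vanishes there. The two sheets are disjoint elsewhere. Hence a small Hamiltonian diffeomorphism, defined near the cone and equal to the identity near $N\times\{\tau_i\}$, takes the old sheets to the new ones. It transports $S$ to $S'$.

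Fix a flattening of $\iota$. The corresponding flattening of $\iota'$ is close to it, and hence so are the resolutions of $\iota'$. Now apply Proposition \ref{prp:flat}.
\end{proof}

\section{Plane curves and proof of Theorem \ref{thm:main}}
\label{sec:proof}

\subsection{Frames}
We work in $T^*(\Sigma\times\R)=T^*\Sigma\times\R^2$. A point $(r,\tau)$ of the plane stands for the covector $-\tau\,dr$ at $r$. Let $\nu$ be the positive conormal bundle of $Y$.

A tubular neighbourhood of $Y$ identifies a neighbourhood of $Y$ in $T^*(\Sigma\times\R)$ with an open subset of $T^*Y\times\R^2$. There $V_-$, $V_+$ and $\nu$ are the products of $Y$ with three half-axes. So $V_\pm\cup\nu$ is a Lagrangian with a corner, which we round in the planar factor. Let $T_\pm$ be the product of $Y$ with the small triangle that is cut off. The rounding can be made arbitrarily small by a Lagrangian isotopy inside $T_\pm$.

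A \emph{frame} of width $b>2$ for a Lagrangian embedding $X_\pm\to M$ is a symplectic embedding into $M$ of a neighbourhood of $(\Sigma\times[-b,b])\cup T_\pm$. In it, the Lagrangian must appear as the rounding of
$$(\Sigma\times\{\pm r\ge2\})\cup V_\pm\cup\nu,$$
where the first and last pieces are collars in $H$ and in $E$.

\begin{lem}
\label{lem:frame}
Let $X_\pm\to M$ be a framed Lagrangian embedding which is a homotopy equivalence. Then it has a Weinstein neighbourhood containing $(\Sigma\times[-b,b])\cup T_\pm$. Moreover, the zero section of $T^*X_\pm$ admits a frame.
\end{lem}
\begin{proof}
Let $L$ be the image, and suppose for definiteness that the sign is $-$. In the planar factor, the rounded corner is a graph with respect to the direction of its bisector. Using this direction for the fibres, we get a Weinstein neighbourhood $O$ which contains $T_-$.

It remains to engulf the Lagrangian $C=V_+\cup(\Sigma\times[2,b])$. Proposition \ref{prp:normal}(1) gives $H_*(C,Y)=0$. Consequently $C$ is exact, and each of its components has boundary outside $Y$. So $C$ can be isotoped within itself into any neighbourhood of the union of a short collar of $Y$ and a three-dimensional polyhedron.

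Apply Lemma \ref{lem:h}(1) in $M\setminus(L\cup T_-)$, using \eqref{eq:excision}, to move the collar and the polyhedron into $O$. The isotopy of $C$ within itself extends to a Hamiltonian isotopy supported away from $L\cup T_-$. Hence a Hamiltonian diffeomorphism which fixes $L\cup T_-$ moves all of $C$ into $O$. Replace $O$ by its preimage.

For the last claim, glue a neighbourhood of $(\Sigma\times[-b,b])\cup T_\pm$ in $T^*(\Sigma\times\R)$ to Weinstein neighbourhoods of $H$ and $E$. This gives a symplectic manifold $M$ containing a framed copy of $X_\pm$. By Proposition \ref{prp:normal}(1) the inclusion is a homotopy equivalence, so in particular $M$ is exact. The first claim moves the frame into $T^*X_\pm$.
\end{proof}

\subsection{The immersion defined by a curve}
Suppose that $X_-\to M$ is framed; the case of $X_+$ is the mirror image. We consider embedded arcs $\gamma$ in a strip $\{|r|\le b,\ 0\le\tau\le\tau_{\max}\}$, which is so thin that its product with $\Sigma$ lies in the frame. We impose the following conditions.
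\begin{itemize}
\item The arc starts at $(-b,0)$ and ends at $(\pm2,0)$. Near both ends it runs along the $r$-axis towards the origin. It meets this axis only where $|r|\ge2$.
\item It meets $\{r=0\}$ in a finite union $J$ of intervals of positive length. Near $J$ it is a graph $r=k'(\tau)$.
\end{itemize}
Replace $(\Sigma\times[-b,-2])\cup V_-$ by $(\Sigma\times\gamma)\cup V_\pm$, and round the corner with $\nu$ on a scale much smaller than that of $\gamma$. This gives a Lagrangian immersion $\iota_\gamma\colon X_\pm\to M$.

Its double points are the intersections of $\Sigma\times\gamma$ with $\nu$. By Proposition \ref{prp:normal}(2), they form the set $N\times J$. Near this set, use $(y,\tau)$ as base coordinates, so that $r$ is the momentum conjugate to $\tau$. Then $\nu$ is the graph of $d(\tau g)$ and $\Sigma\times\gamma$ is the graph of $dk$. Translating by $-dk$, we see that $\iota_\gamma$ is a crossing immersion.

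Each circle $c_j\times\{\tau_i\}$ bounds a preferred immersed disc in $X^\circ$. In the first sheet, push the circle slightly off $N$ into $D$, follow $\gamma$ backwards to $H$, and cap off with $d_j^H$. In the second sheet, push it off $N$ in the same way, follow $\nu$ outwards to $E$, and cap off with $d_j^E$. For different levels we use parallel copies. Discs homologous to these in $X^\circ$ are called \emph{standard}, and so is a Whitney system with standard discs.

\begin{lem}
\label{lem:standard}
Let $M$ be exact and simply connected. Then $\iota_\gamma$ has a standard Whitney system with any given levels. If there is exactly one level in each component of $J$, a standard system at some of these levels extends to one at all of them.
\end{lem}
\begin{proof}
Assume first that each component of $J$ contains at most one level. By Proposition \ref{prp:normal}(3), all intersection numbers of the preferred discs vanish. After adding local kinks, each disc has zero signed self-intersection, and then the framing extends over it.

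Treat the discs in order, beginning with any that are already given. Remove each intersection of a disc with itself or with an earlier disc by tubing into a parallel copy of the dual sphere of the disc that is hit (Norman's trick \cite{Norman}). For each dual sphere the signs of the copies add up to zero. So the homology classes are unchanged, and the framings still extend. For several levels in the same component of $J$, use parallel copies of the resulting discs.

The frame determines a map $K\to M$ up to homotopy. The spheres in Lemma \ref{lem:exist} are homologous to the images of $d_j^H\cup d_j^E$. They are therefore null-homologous, and hence null-homotopic. Now apply Lemma \ref{lem:exist}.
\end{proof}

\subsection{Inverting the embedding}
Call $\gamma$ \emph{simple} if it ends at $(2,0)$ and $J$ is a single interval, which is traversed in the direction of decreasing $\tau$. Such an arc lies in $\{r<0\}$ before $J$ and in $\{r>0\}$ after $J$. Choose $2<b'<b$ such that the only part of $\gamma$ on the segment $[-b',b']\times\{0\}$ is a final piece $[2,b']\times\{0\}$.

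Take the Whitney system $S$ with one level that is constructed in Lemma \ref{lem:standard}. Its discs, and the homologies which show that they are standard, avoid the part of $X_+$ that lies near $\Sigma\times[-b',b']$. By general position, we may assume that the cone avoids $\Sigma\times[-b',b']$. It then also avoids $T_+$, once the rounding is made small enough.

A resolution $e\colon X_+\to M$ of $(\iota_\gamma,S)$ with small parameters therefore has a frame of width $b'$, obtained by restricting the given frame. When the given Lagrangian is the zero section of $T^*X_-$, we call such an $e$ \emph{special}. Special embeddings $X_-\to T^*X_+$ are defined in the mirror way.

\begin{prop}
\label{prp:inverse}
For every special embedding $e\colon X_\pm\to T^*X_\mp$ there is a special embedding $e'\colon X_\mp\to T^*X_\pm$ such that $e\circ e'$ is invertible.
\end{prop}

\begin{proof}
We treat $e\colon X_+\to M=T^*X_-$, with $\gamma$ and $S$ as above. By Lemma \ref{lem:frame}, a Weinstein neighbourhood $O\subset T^*X_+$ of $e$ contains a frame. In this frame take a mirror simple arc $\gamma'$, lying very close to the $r$-axis. Carry out the construction above inside $O$. This gives a standard Whitney system $S'$ for $\iota_{\gamma'}\colon X_-\to O$, and a special embedding $e'$. Regarding $O$ as a subset of $M$, we have
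$$[e\circ e']=[\iota_{\gamma'},S'],$$
where brackets denote equivalence classes of morphisms $X_-\to X_-$.

Let $\Gamma$ be the arc that follows $\gamma$ until it reaches $(b',0)$ and then follows $\gamma'$. It meets $\{r=0\}$ in two intervals, $J_1$ coming from $\gamma$ and $J_2$ coming from $\gamma'$. The interval $J_2$ lies below $J_1$, and each contains one level. Between the two intervals $\Gamma$ lies in $\{r>0\}$, and elsewhere it lies in $\{r\le0\}$. The immersion $\iota_{\gamma'}\colon X_-\to M$ is obtained from $\iota_\Gamma$ by resolving the double locus $N\times J_1$ by means of $S$.

We use the following principle twice. Consider a smooth family of crossing immersions with the same double locus, which is fixed near that locus. Assume that every member has a standard Whitney system with given levels, one in each component of $J$. By Proposition \ref{prp:independent}, the class of each member does not depend on the standard system. By Lemma \ref{lem:persist} it is locally constant, and hence constant along the family.

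\emph{Step 1: resolving both crossings together.} The discs of $S$ are standard also for $\iota_\Gamma$. By Lemma \ref{lem:standard}, $S$ extends to a standard system $S\cup S_2$ for $\iota_\Gamma$. Shrink the resolution of $N\times J_1$ as in Proposition \ref{prp:resolve}(1), until it avoids the discs and the cone of $S_2$.

This is a family of crossing immersions starting at $\iota_{\gamma'}$, and it is fixed near $N\times J_2$. Every member has a standard system, by Lemma \ref{lem:exist} applied to the discs of $S'$. At the end of the family we may use the standard system $S_2$. A resolution of the last member with respect to $S_2$ is a resolution of $(\iota_\Gamma,S\cup S_2)$. The principle gives
$$[e\circ e']=[\iota_\Gamma,S\cup S_2].$$

\emph{Step 2: merging the crossings.} Deform the part of $\Gamma$ between $J_1$ and $J_2$, within $\{r>0\}$ and keeping it fixed near its ends, until it is a graph $r=k'(\tau)>0$. Then multiply this part of $k'$ by $s\in[0,1]$, and call the resulting arcs $\Gamma_s$.

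For $s>0$ the double locus stays the same and the family is fixed near the levels. This is all that Lemma \ref{lem:persist} requires, so the argument for the principle applies. Using Lemma \ref{lem:standard}, we conclude that $[e\circ e']$ is the class of $\iota_{\Gamma_s}$ with any standard system, for every $s>0$.

The arc $\Gamma_0$ lies in $\{r\le0\}$. It meets $\{r=0\}$ in a single interval, which contains both levels. Let $S_0$ be a standard system for $\iota_{\Gamma_0}$ at these two levels. Its discs are standard for $\iota_{\Gamma_s}$ as well. Lemma \ref{lem:persist}, applied for small $s$, gives
$$[e\circ e']=[\iota_{\Gamma_0},S_0].$$

\emph{Step 3: straightening the arc.} For $\Gamma_0$, the function $k'$ does not change sign across the interval. So the empty system is sufficient, and $[\iota_{\Gamma_0},S_0]=[\iota_{\Gamma_0},\emptyset]$ by Proposition \ref{prp:resolve}(2). The latter is the class of any embedding close to $\iota_{\Gamma_0}$.

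Push $\Gamma_0$ slightly into $\{r<0\}$ to obtain such an embedding. Within $\{r<0\}$, the new arc is isotopic to the segment $[-b,-2]\times\{0\}$, and this isotopy creates no double points. The embedding is therefore isotopic to a parametrisation of the zero section. Hence $e\circ e'$ is invertible.
\end{proof}

By Lemma \ref{lem:frame} the zero section of $T^*X_-$ has a frame, so there is a special embedding $e_0\colon X_+\to T^*X_-$. Applying Proposition \ref{prp:inverse} twice, we obtain $e_1\colon X_-\to T^*X_+$ and $e_2\colon X_+\to T^*X_-$ such that both $e_0\circ e_1$ and $e_1\circ e_2$ are invertible. Thus $e_1$ has a left inverse and a right inverse, and so it is invertible. Theorem \ref{thm:main} now follows from Lemma \ref{lem:swindle}.

\subsection{Proof of Corollary \ref{cor:main}}
If $X_-$ and $X_+$ are homeomorphic, their intersection forms are isomorphic for suitable orientations. By Wall's theorem \cite{Wall} they are h-cobordant, and Theorem \ref{thm:main} applies.

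Conversely, symplectomorphic cotangent bundles have homotopy equivalent bases. By Freedman's classification \cite{Freedman}, homotopy equivalent closed simply connected smooth four-manifolds are homeomorphic. Finally, Donaldson's pair from Section \ref{sec:examples} is a counterexample to Conjecture \ref{conj}. \qed

\end{document}
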